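\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\rr{\mathbb{R}}\def\zz{\mathbb{Z}}\def\ee{\mathbb{E}}\def\pp{\mathbb{P}}
\def\e{\mathrm{e}}\def\d{\mathrm{d}}\def\1{\mathbf{1}}\def\eps{\varepsilon}
\def\W{\mathcal{W}}\def\E{\mathcal{E}}\def\G{\mathcal{G}}
\def\Var{\mathrm{Var}}\def\negl{\mathrm{negl.}}

\title{Strong approximation of interacting diffusions\\ by the largest GUE eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Take $N$ Brownian particles, each pushed by its predecessor through a fixed convex potential $V$ of O'Connell-Yor type. No exact solution is known unless $V$ is exponential. For narrow wedge initial data, we couple the last particle to the largest eigenvalue of Hermitian Brownian motion with an error that is a power of $\log N$, while both fluctuate on the scale $N^{1/3}$. The two rescaled distribution functions agree up to a relative error $N^{-1/3}(\log N+|x|)^C$, in both tails, for $|x|\le N^c$. This gives the Tracy-Widom law at a rate that is optimal up to logarithms, and moderate deviations with the constants $4/3$ and $1/12$. In equilibrium, we determine the variance of the height function up to an error $N^{1/3}(\log N)^C$. The proof replaces the particles one at a time by reflected Brownian motions, and shows that replacing the $k$th particle costs only about $1/k$.
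\end{abstract}

\section{Introduction}

Let $B_1,B_2,\dots$ be independent standard Brownian motions. The semi-discrete polymer of O'Connell and Yor \cite{OY1} has partition function
\[
Z_{N,t}=\int_{0=s_0\le s_1\le\dots\le s_N=t}\e^{\sum_{j=1}^N (B_j(s_j)-B_j(s_{j-1}))}\,\d s_1\cdots\d s_{N-1}.
\]
It is one of the few positive temperature models in the Kardar-Parisi-Zhang (KPZ) class whose fluctuations are known in detail. For $t$ proportional to $N$, Sepp\"al\"ainen and Valk\'o \cite{SV} found that $\log Z_{N,t}$ fluctuates on the scale $N^{1/3}$. O'Connell \cite{O} computed its law, and Borodin, Corwin and Ferrari \cite{BCF} obtained the GUE Tracy-Widom limit.

By It\^o's formula, $x_j(t)=\log Z_{j,t}$ solves
\begin{equation}\label{system}
\d x_j=-V'(x_j-x_{j-1})\,\d t+\d B_j
\end{equation}
with $V(x)=\e^{-x}$. The equations make sense for other potentials, but the exact formulas are lost. The conjecture is that the choice of $V$ affects only the scaling constants; see \cite[Appendix A]{SS} and \cite{WFS}. For weakly asymmetric versions of \eqref{system}, Diehl, Gubinelli and Perkowski \cite{DGP} derived the stochastic Burgers equation. For \eqref{system} itself, Landon, Noack and Sosoe \cite{LNS} introduced a class of convex potentials and proved that the equilibrium variance in a characteristic direction is of order $N^{2/3}$. They named universality and moderate deviations as the next problems. Landon and Sosoe then found the upper tail for this class up to constants in the exponent \cite{LS1}, and the cubic lower tail in the exponential case \cite{LS2}.

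The subject of this paper is the size of the non-universal part of $x_N(t)$. For sums of independent random variables there are three classical answers to the corresponding question: the Berry-Esseen bound, Cram\'er's theorem on the ratio of tails, and the coupling of Koml\'os, Major and Tusn\'ady \cite{KMT}. We prove an analog of each for every potential in the class of \cite{LNS}, with the largest GUE eigenvalue in the role of the Gaussian. After an affine change of coordinates, the dependence on $V$ is at most a power of $\log N$. This is close to best possible. Even in solvable models, the first correction to the Tracy-Widom law is a shift of the height of order one, as Ferrari and Frings showed \cite{FF}.

Strong approximation was used by Bodineau and Martin \cite{BM} and by Baik and Suidan \cite{BS} to prove universality for last passage percolation in thin rectangles. There the errors from different rows are added in absolute value. In our regime that would give an error of order $N$, so nearly all of it has to cancel.

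We use Lindeberg replacement, in the spirit of the moment matching theorems for random matrices \cite{TV}; see \cite{SX} for the rate $N^{-1/3+o(1)}$ at the edge of Wigner matrices. The idea of interpolating in time between a growth model and a solvable model with the same invariant measure appears in the work of Quastel and Sarkar on exclusion processes \cite{QS}. We also rely on the Burke property \cite{OY1} and on the Brownian Gibbs resampling of Corwin and Hammond \cite{CH}. The main new ingredient is a multiscale identity which confines the cost of a replacement to the places where the two largest eigenvalues nearly collide.

\section{Definition of model and statement of results}

We work with the potentials of \cite[Definition 2.1]{LNS}.

\begin{definition}
A smooth, convex, nonincreasing function $V\ge0$ is of O'Connell-Yor type if, for some positive $c,c_0,C$, we have $V(x)\ge cx^2$ for $x\le -C$ and
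\begin{equation}\label{OYtype}
c_0V''(x)\le -V'''(x)\le c_0^{-1}V''(x)+C\1_{\{x\ge -C\}}.
\end{equation}
\end{definition}

An example is $V(x)=\e^{-x}+\e^{-2x}$. We fix such a $V$ and a parameter $\theta>0$. Let
\[
\nu_\theta(\d u)=Z(\theta)^{-1}\e^{-\theta u-V(u)}\,\d u
\]
be the associated probability measure and let $\kappa_1,\kappa_2,\kappa_3$ be its first three cumulants. We show in Appendix \ref{a:kappa} that $\kappa_3>0$, so the curvature hypothesis of \cite{LNS} always holds. Set
\[
\gamma:=(2/\kappa_3)^{1/3}.
\]

The \emph{narrow wedge solution} is defined recursively. Put $x_1=B_1$. Given $x_{j-1}$, let $x_j$ be the decreasing limit of the solutions of \eqref{system} as $x_j(0)\downarrow-\infty$. It is finite for $t>0$ (Section \ref{s:path}), and it equals $\log Z_{j,t}$ when $V(x)=\e^{-x}$.

\subsection{Link with Dyson Brownian motion}

Let $\lambda_k(t)\ge\lambda_k^{(2)}(t)$ be the two largest eigenvalues of a $k\times k$ Hermitian Brownian motion started at $0$. We normalize it so that the eigenvalues at time $1$ have density proportional to $\prod_{i<j}(y_i-y_j)^2\prod_i\e^{-y_i^2/2}$. By \cite{BJ,OY2}, if $B$ is an independent Brownian motion, then as processes
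\begin{equation}\label{reflect}
\lambda_{k+1}(t)\stackrel{d}{=}\sup_{0\le r\le t}\big(\lambda_k(r)+B(t)-B(r)\big).
\end{equation}
Thus $\lambda_N$ has the law of the $N$th particle when the force $-V'$ is replaced by hard reflection.

\subsection{Observable and statement of results}

We center both models along their characteristic lines:
\begin{align*}
X_k(s)&:=x_k(k\kappa_2+s)-\theta(k\kappa_2+s)-k\kappa_1,\\
\Lambda_k(s)&:=\lambda_k(k\gamma^{-2}+s)-\gamma(k\gamma^{-2}+s)-k\gamma^{-1}.
\end{align*}
Both are set to $-\infty$ when the time argument is negative, and $\Lambda^{(2)}_k$ is defined from $\lambda_k^{(2)}$ in the same way. Let
\[
\chi^V_k:=\gamma k^{-1/3}X_k(0),\qquad \chi_k:=\gamma k^{-1/3}\Lambda_k(0),\qquad \pi_k(x):=\min\{\pp[\chi_k\le x],\pp[\chi_k>x]\}.
\]
By scaling, $\chi_k$ has the law of the rescaled largest GUE eigenvalue $k^{1/6}(\lambda_k(1)-2\sqrt k)$. Throughout the paper, $c$ and $C$ denote positive constants depending only on $V$ and $\theta$, and $N$ is large in terms of $V$ and $\theta$.

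Our main result is proven in Section \ref{s:main}, together with Theorems \ref{t:barrier} and \ref{t:coupling}.

\begin{theorem}\label{t:one}
For all $|x|\le N^c$,
\[
\big|\pp[\chi_N^V\le x]-\pp[\chi_N\le x]\big|\le\frac{(\log N+|x|)^C}{N^{1/3}}\,\pi_N(x).
\]
\end{theorem}

\begin{cor}\label{c:TW}
Let $F_{\rm TW}$ be the GUE Tracy-Widom distribution function. For fixed $x_0\in\rr$ and large $N$,
\[
\sup_{x\ge x_0}\big|\pp[\chi^V_N\le x]-F_{\rm TW}(x)\big|\le N^{-1/3}(\log N)^C.
\]
If $x=x(N)\to\infty$ and $x\le N^c$, then
\[
\log\pp[\chi_N^V>x]\sim-\tfrac43x^{3/2},\qquad \log\pp[\chi_N^V\le-x]\sim-\tfrac1{12}x^3.
\]
\end{cor}

Indeed, for $\chi_N$ the first estimate holds with error $O_{x_0}(N^{-2/3})$ by \cite{JM}, and the tail asymptotics hold for $x\le N^{1/10}$ by \cite{BBBK}.

\medskip
\noindent{\bf Remark.} With this centering the exponent $1/3$ cannot be improved. Replacing $V$ by $V(\cdot-a)$ adds $(N-1)a$ to $x_N$, adds $a$ to $\kappa_1$, and preserves $\kappa_2$ and $\kappa_3$. It therefore shifts $\chi_N^V$ by $-a\gamma N^{-1/3}$. So the error can be $o(N^{-1/3})$ for at most one translate of a given potential.
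\medskip

The same rate holds for all multi-point distributions, uniformly in the number of points. Write $\W:=[-N^{2/3}\log N,N^{2/3}\log N]$.

\begin{theorem}\label{t:barrier}
For every function $g:\W\to(-\infty,\infty]$,
\[
\big|\pp[X_N\le g\text{ on }\W]-\pp[\Lambda_N\le g\text{ on }\W]\big|\le N^{-1/3}(\log N)^C.
\]
\end{theorem}

In particular, the rescaled finite-dimensional distributions of $X_N$ have the same limit as those of $\Lambda_N$, the parabolic Airy$_2$ process. The next statement concerns the processes before rescaling.

\begin{theorem}\label{t:coupling}
{\rm(i)} There is a coupling of $X_N(0)$ and $\Lambda_N(0)$ such that
\[
|X_N(0)-\Lambda_N(0)|\le(\log N+|\chi_N|)^C\qquad\text{whenever }|\chi_N|\le N^c.
\]
{\rm(ii)} There is a coupling of the processes $X_N$ and $\Lambda_N$ such that
\[
\sup_{s\in\W}\ee|X_N(s)-\Lambda_N(s)|\le(\log N)^C.
\]
\end{theorem}

We turn to the height function of \cite{LNS}. Let $W_{N,t}(\theta_1,\theta_2)$ be the value of $x_N(t)$ when \eqref{system} holds for all $j\ge1$, $x_0$ is an independent Brownian motion with drift $\theta_2$ started at $0$, and the initial spacings are independent with law $\nu_{\theta_1}$. For $\theta_1=\theta_2$ the law of the spacings is invariant \cite[Proposition 2.2]{LNS}. With $\beta$ a two-sided standard Brownian motion independent of $\Lambda_N$, set
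\[
W^V_{N,t}:=W_{N,t}(\theta,\theta)-\theta t-N\kappa_1,\qquad W^{\rm Br}_{N,t}:=\beta(t-N\kappa_2)+\sup_y\big(\Lambda_N(y)-\beta(y)\big).
\]
As we recall in Section \ref{s:eq}, $W^{\rm Br}_{N,t}$ is a centered equilibrium height of the reflected system. In the characteristic direction its rescaled limit is the Baik-Rains law \cite{FSW}.

\begin{theorem}\label{t:eq}
Let $0\le t\le 2N\kappa_2$. For every $f\in C^2(\rr)$ with $|f''|\le1$,
\[
\big|\ee f(W^V_{N,t})-\ee f(W^{\rm Br}_{N,t})\big|\le N^{1/3}(\log N)^C.
\]
In particular, $\Var(W^V_{N,t})=\Var(W^{\rm Br}_{N,t})+O(N^{1/3}(\log N)^C)$.
\end{theorem}

For smooth functions of the rescaled height $N^{-1/3}W^V_{N,t}$, this is again the rate $N^{-1/3}(\log N)^C$.

\section{Tools and techniques}

\subsection{Conventions}

We use a parameter $K$ with $(\log N)^2\le K\le N^{c_1}$, where $c_1>0$ is a small constant. A quantity is \emph{negligible}, written $\negl$, if it is at most $N^C\e^{-K}$ in absolute value. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Set
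\[
k_0:=\lceil K^{200}\rceil,\qquad \ell:=K^{20},\qquad a_*:=N^{1/3}K^{-8},\qquad \W_n:=[-K^2n^{2/3},K^2n^{2/3}].
\]
A function $f$ is \emph{$A$-regular} on an interval if $|f(t)-f(s)|\le A(1+|t-s|)^{1/2}$ there. A standard Brownian motion or bridge is w.o.p. $C\sqrt K$-regular on a given interval of length at most $N^C$.

\subsection{Rows}

An \emph{input} is a piecewise continuous function $h$ with values in $[-\infty,\infty)$ which is locally bounded above. Let $w:=-V'$ and $w(+\infty)=0$. Let $B$ be a Brownian motion, called the \emph{noise}. The \emph{output} $o$ of a \emph{$V$-row} solves
\[
\d o=(w(o-h)-\theta)\,\d t+\d B.
\]
The output of a \emph{reflecting row} started at time $t_0$ is
\[
o(t)=B(t)-\gamma t+\max\Big\{o(t_0)-B(t_0)+\gamma t_0,\ \sup_{t_0\le r\le t}\big(h(r)-B(r)+\gamma r\big)\Big\}.
\]
In both cases $u:=o-h$ is the \emph{gap}. The starting value $-\infty$ is allowed, as a decreasing limit, and is used unless another is specified. Writing $o^V$ and $o^R$ for the two outputs, define
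\[
Th(s):=o^V(s+\kappa_2)-\kappa_1,\qquad Rh(s):=o^R(s+\gamma^{-2})-\gamma^{-1}.
\]
By \eqref{reflect}, $R\Lambda_k$ has the law of $\Lambda_{k+1}$.

A \emph{profile at level $n$} is an input on $D_n:=[-N^2,N^2]-n\kappa_2$. Let $T_1,T_2,\dots$ be independent copies of $T$, with $T_n$ started at the left end of $D_{n-1}$. Then $T_{m,n}:=T_n\circ\dots\circ T_{m+1}$ takes profiles at level $m$ to profiles at level $n$, and we may assume that $X_n=T_{m,n}X_m$. The processes $\Lambda_k$ are independent of these rows.

Let $x\oplus y:=c_0^{-1}\log(\e^{c_0x}+\e^{c_0y})$. A functional $\Phi$ of an input, with values in $[-\infty,\infty)$, is \emph{admissible} if it is nondecreasing and
\[
\Phi(h+x)=\Phi(h)+x\quad(x\in\rr),\qquad \Phi(h\oplus h')\le\Phi(h)\oplus\Phi(h').
\]
The following lemma is our substitute for a polymer representation. It uses the first inequality of \eqref{OYtype}, as does the bound on mixed derivatives in \cite{LNS}.

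\begin{lemma}\label{l:sub}
For each $s$ and each realization of the noise, $h\mapsto Th(s)$ is admissible. Consequently, if $\Phi$ is admissible then so is $\Phi\circ T_{m,n}$.
\end{lemma}

Write $h|_S$ for the function equal to $h$ on $S$ and to $-\infty$ elsewhere, and let $\delta_y:=0|_{[y,y+1)}$ for $y\in\zz$. If $\Phi$ is admissible and depends only on the input on an interval of length at most $N^C$, then
\begin{equation}\label{max}
\max_y\Big(\inf_{[y,y+1)}h+\Phi(\delta_y)\Big)\le\Phi(h)\le\max_y\Big(\sup_{[y,y+1)}h+\Phi(\delta_y)\Big)+C\log N.
\end{equation}
Since $h=h|_S\oplus h|_{S^c}$, we also have, for $x\ge1$,
\begin{equation}\label{cut}
\Phi(h|_S)\le\Phi(h)-x\quad\Longrightarrow\quad\Phi(h)-C\e^{-c_0x}\le\Phi(h|_{S^c})\le\Phi(h).
\end{equation}

\subsection{Replacing one row}

This subsection is heuristic. A Brownian input of slope $b$ leaves a stationary $V$-row as a Brownian motion of the same slope. It is raised on average by the mean of $\nu_{\theta+b}$, which is $\kappa_1-\kappa_2b+\kappa_3b^2/2+O(b^3)$. For a reflecting row the mean gap is $(\gamma+b)^{-1}$. The shifts in $T$ and $R$ remove the first two terms, and our choice of $\gamma$ makes the quadratic terms agree.

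We pass from $X_N$ to $\Lambda_N$ through the hybrids $T_{k,N}\Lambda_k$. The slopes that matter at level $k$ are of order $k^{-1/3}$. One may therefore hope that the $k$th step costs $b^3\approx1/k$, which sums to $\log N$. Pathwise, however, $T\Lambda_k-R\Lambda_k$ is of order one. There are three obstacles.
\begin{enumerate}
\item[(1)] The two rows have the same output law only for Brownian input. We move the interface between a $V$-row and a reflecting row across the profile in small steps. By the Gibbs property, a step sees a free Brownian bridge unless $\Lambda_k$ is close to $\Lambda_k^{(2)}$. Level repulsion gives this event probability about $1/k$.
\item[(2)] The fourth cumulants do not match, so the path is not exactly Brownian at the interface. We correct it by a weight, which is $1+O(L^{-2})$ for an interface of width $L$. We then widen the interface through dyadic scales. At scale $L$ we pay $L^{-2}$ for the weight, $L^{1/2}$ for the change of height, and $L^{3/2}/k$ for the near collision. The product is $1/k$ at every scale.
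\item[(3)] Near collisions must remain rare at the random location to which the later rows are sensitive. By \eqref{max} this location is essentially a maximizer, and a correlation inequality applies.
\end{enumerate}

\subsection{Organization of the remainder of the paper}

Section \ref{s:main} proves the narrow wedge theorems from two propositions. Section \ref{s:rows} collects the properties of a single row, including Lemma \ref{l:sub}. The two propositions are proven in Sections \ref{s:rep} and \ref{s:loc}. Section \ref{s:eq} treats the equilibrium case. All estimates on Dyson Brownian motion are in Appendix \ref{a:dbm}, which is independent of the other proofs.

\subsection{Future perspectives}

Our powers of $\log N$ are large and our exponent $c$ is small. We expect that the logarithms can be removed, and that the tail asymptotics hold for all $1\ll x\ll N^{2/3}$. In equilibrium we obtain the rate $N^{-1/3+o(1)}$ only for smooth test functions. General deterministic initial data are not treated, since the argument uses the Gibbs property of the comparison profile.

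\section{Proof of the narrow wedge theorems}\label{s:main}

Given $x\in\rr$ and $\eta>0$, write $\langle y\rangle:=\min\{\max\{y-x,0\},\eta\}$. The following estimate is the core of the paper.

\begin{prop}\label{p:rep}
Let $k_0\le k<N$, $x\in\rr$ and $1\le\eta\le N^4$. Let $\Phi_1,\dots,\Phi_m$ be deterministic admissible functionals depending only on the input on $2\W_{k+1}$, and let $\mu$ be a probability vector. Suppose that
\[
|F(h)-F(h')|\le\sum_i\mu_i\,|\langle\Phi_i(h)\rangle-\langle\Phi_i(h')\rangle|
\]
for all inputs. Then, with $a$ running over the powers of $2$ in $[1,a_*]$,
\[
|\ee F(T\Lambda_k)-\ee F(\Lambda_{k+1})|\le\frac{K^{C_1}}k\sum_{a,i}\mu_i\min\Big\{1,\frac\eta a\Big\}\pp\big[\Phi_i(\Lambda_{k+1})\in[x-a,x+\eta+a]\big]+\negl
\]
The constant $C_1$ depends only on $V$ and $\theta$.
\end{prop}

The second ingredient says that at level $k$ only the window $2\W_k$ matters.

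\begin{prop}\label{p:loc}
The following holds w.o.p. For all $k_0\le k\le N$ and $h\in\{X_k,\Lambda_k,T_k\Lambda_{k-1}\}$, we have $|h|\le K^5k^{1/3}$ on $2\W_k$ and
\[
0\le T_{k,N}h-T_{k,N}(h|_{2\W_k})\le N\e^{-K}\qquad\text{on }\W_N.
\]
\end{prop}

We combine them as follows.

\begin{lemma}\label{l:boot}
Let $\Phi(h)=\sup_{\W}(h-g)$, with $g$ bounded below and not identically $+\infty$. Suppose that $\pi:\rr\to[\e^{-K/2},\infty)$ satisfies
\begin{equation}\label{weight}
\pi(x')\le C\pi(x),\qquad \pp[|\Phi(\Lambda_N)-x|\le a]\le C\pi(x)\,a/a_*
\end{equation}
whenever $|x-x'|\le4a_*$ and $1\le a\le4a_*$. Then for all $x$,
\[
\big|\pp[\Phi(X_N)\le x]-\pp[\Phi(\Lambda_N)\le x]\big|\le K^CN^{-1/3}\pi(x).
\]
\end{lemma}

\begin{proof}
Let $\eta:=K^{C_1+2}$. For $c_1$ small we have $\eta+K^{72}\le a_*$. Define
\[
Y_k:=\Phi\big(T_{k,N}(\Lambda_k|_{2\W_k})\big),\qquad Q_k(x):=\frac1\eta\int_x^{x+\eta}\pp[Y_k\le y]\,\d y=1-\frac{\ee\langle Y_k\rangle}\eta.
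\]
Note that $Y_N=\Phi(\Lambda_N)$. Let $\Phi'(h):=\Phi(T_{k+1,N}(h|_{2\W_{k+1}}))$, so that $Y_{k+1}=\Phi'(\Lambda_{k+1})$. By Proposition \ref{p:loc} at levels $k$ and $k+1$, the difference $Y_k-\Phi'(T_{k+1}\Lambda_k)$ is w.o.p. negligible. Apply Proposition \ref{p:rep} to $F=\langle\Phi'\rangle$ conditionally on $T_{k+1,N}$, and then average. For $a\ge\eta$ we have $\pp[Y_{k+1}\in[x-a,x+\eta+a]]\le Q_{k+1}(x+3a)-Q_{k+1}(x-3a)$, and the terms with $a<\eta$ are dominated by $a=\eta$. Hence
\[
|Q_k(x)-Q_{k+1}(x)|\le\frac{K^{C_1+1}}k\max_{\eta\le a\le a_*}\frac{Q_{k+1}(x+3a)-Q_{k+1}(x-3a)}a+\negl
\]
Let $\mathcal D:=\max_{k_0\le k\le N}\sup_x|Q_k(x)-Q_N(x)|/\pi(x)$, which is finite. By \eqref{weight}, the last numerator is at most $C(a/a_*+\mathcal D)\pi(x)$. Summing over $k$ gives
\[
\mathcal D\le CK^{C_1+1}\log N\Big(\frac1{a_*}+\frac{\mathcal D}\eta\Big)+N^C\e^{-K/2}.
\]
The coefficient of $\mathcal D$ on the right is below $1/2$, so $\mathcal D\le K^CN^{-1/3}$.

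Admissible functionals are $1$-Lipschitz in the supremum norm. Proposition \ref{p:loc} at level $k_0$ thus gives $|\Phi(X_N)-Y_{k_0}|\le K^{72}$ w.o.p. Up to negligible errors, $\pp[\Phi(X_N)\le x]$ therefore lies between $Q_{k_0}(x-K^{72}-\eta)$ and $Q_{k_0}(x+K^{72})$. Replace $Q_{k_0}$ by $Q_N$ and use \eqref{weight} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:barrier}]
We may assume that $g$ is as in Lemma \ref{l:boot}, the other cases being trivial. Take $K=(\log N)^2$ and $\pi=1$. By Lemma \ref{l:shift}, for $1\le b\le N^{1/3}K^{-5}$,
\[
\pp[|\Phi(\Lambda_N)-x|\le a]\le C\,\pp[|\Phi(\Lambda_N)-x-b|\le a]+\negl
\]
Averaging over $b=3a,6a,\dots$ gives \eqref{weight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
Take $\Phi(h)=h(0)$ and $\pi(y)=\pi_N(\gamma N^{-1/3}y)+\e^{-K/2}$. In the range $|\gamma N^{-1/3}y|\le K$, the conditions \eqref{weight} follow from the upper bound on the density in Lemma \ref{l:gue}. Outside this range they follow from \eqref{LR}, since all the probabilities involved are below $\e^{-K}$. Given $x$, choose $K=(\log N)^2+C(1+|x|)^3$, so that $\e^{-K/2}\le\pi_N(x)$ by \eqref{LR}. Now apply Lemma \ref{l:boot} at the point $\gamma^{-1}N^{1/3}x$.
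\end{proof}

\begin{proof}[Proof of Theorem \ref{t:coupling}]
(i) Let $\delta$ be a large constant multiple of the factor $N^{-1/3}(\log N+|x|)^C$ in Theorem \ref{t:one}. Let $|x|\le N^c$ with $c$ small. By Lemma \ref{l:gue}, on $[x-\delta,x+\delta]$ the function $\pi_N$ varies by at most a factor $2$, and the density of $\chi_N$ is at least $c\,\pi_N$. Theorem \ref{t:one} then gives
\[
\pp[\chi^V_N\le x-\delta]<\pp[\chi_N\le x]\le\pp[\chi_N^V\le x+\delta].
\]
So the quantile coupling has the stated property.

(ii) Take $K=(\log N)^2$, $x=-N^3$ and $\eta=2N^3$. Let $\mu$ be a probability measure on $\W$ with finitely many atoms $s_i$, and let $f$ be $1$-Lipschitz for the pseudometric $\sum_i\mu_i|\langle y_i\rangle-\langle y_i'\rangle|$. Telescope as in Lemma \ref{l:boot}, using $\Phi_i(h)=T_{k+1,N}(h|_{2\W_{k+1}})(s_i)$ and bounding the probabilities in Proposition \ref{p:rep} by $1$. This gives
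\[
\big|\ee f\big((X_N(s_i))_i\big)-\ee f\big((\Lambda_N(s_i))_i\big)\big|\le K^C.
\]
By Kantorovich duality, some coupling of the processes has $\int\ee|\langle X_N(s)\rangle-\langle\Lambda_N(s)\rangle|\,\mu(\d s)\le K^C$. This expression is affine in $\mu$, and affine and weakly continuous in the coupling. The couplings of two laws on $C(\W)$ form a compact convex set. By the minimax theorem, a single coupling works for all $\mu$. Finally, the truncation at $\pm N^3$ costs $o(1)$, by \eqref{crude} below and Gaussian tail bounds for the matrix entries.
\end{proof}

\section{Auxiliary results on a single row}\label{s:rows}

\subsection{Pathwise estimates}\label{s:path}

Since $V$ is convex, nonincreasing and bounded below, $w$ decreases to $0$ at $+\infty$. By \eqref{OYtype}, $V''$ is nonincreasing. Integrating \eqref{OYtype} gives $V''\ge c_0w$, so $w$ grows at least exponentially at $-\infty$. In particular, the solutions of $z'=w(z)$ and of $z'=w(z)-\theta$ at a fixed positive time are bounded below uniformly in $z(0)$.

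\begin{proof}[Proof of Lemma \ref{l:sub}]
Put $y=o-B+\theta t$ and $\tilde h=h-B+\theta t$, so that $y'=w(y-\tilde h)$. The right side is nonnegative, nonincreasing in $y$ and nondecreasing in $\tilde h$. Hence solutions are global and unique, they obey the comparison principle, and the distance between two solutions with the same input is nonincreasing. Adding a constant to $h$ and $o$ preserves the equation.

Let $Z=\e^{c_0y}$ and $H=\e^{c_0\tilde h}$. Then $Z'=Z\,\Gamma(H/Z)$, where $\Gamma(r)=c_0w(-c_0^{-1}\log r)$ and $\Gamma(0)=0$. We compute
\[
\Gamma''(r)=\frac{(-V'''-c_0V'')(-c_0^{-1}\log r)}{c_0r^2}\ge0.
\]
So $(Z,H)\mapsto Z\Gamma(H/Z)$ is convex and homogeneous of degree one, hence subadditive. If $Z_1,Z_2$ are solutions for $H_1,H_2$, then $Z_1+Z_2$ is a supersolution for $H_1+H_2$. Compare, and let the starting values tend to $-\infty$.
\end{proof}

We record a crude bound. Let $B_j^*=\sup_{t\le2n\kappa_2}|B_j(t)|$. If $x_{j-1}\ge m$ from some time on, then $y=x_j-B_j$ satisfies $y'\ge w(y+B_j^*-m)$. Thus $x_j$ becomes finite immediately, and $x_j\ge m-2B_j^*-C$ after a further time $\kappa_2/2$. In the other direction, $y'\le w(0)$ whenever $x_j\ge x_{j-1}$. By induction on $j$,
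\begin{equation}\label{crude}
|X_n(s)|\le Cn^2+2\sum_{j\le n}B_j^*\qquad\text{for }|s|\le n\kappa_2/2.
\end{equation}

The contraction argument in the next lemma is adapted from \cite[Appendix D]{LNS}.

\begin{lemma}\label{l:path}
Let $A\ge1$ and $E\ge0$. Consider a row of either type whose input and noise are $A$-regular on $[0,t]$, with $u(0)\le E$. Then $u(t)\le CA^2+(E-ct)_+$. If $t\ge C(A^2+E)$, then also $u(t)\ge-CA$, and any two such solutions with the same input and noise differ by at most $\e^{-ct}$ from time $t$ on. For the reflecting row they coincide from time $t$ on.
\end{lemma}

\begin{proof}
For the $V$-row, $\d u=(w(u)-\theta)\d t+\d D$, where $D=B-h$ is $2A$-regular. Choose $M$ with $w(M)\le\theta/2$. Integrating from the last time at which $u\le M$, or from $0$ if there is none, gives the upper bound. On $[t-1,t]$ the function $z(r)=u(r)-D(r)+D(t)$ satisfies $z'\ge w(z+3A)-\theta$. So $u(t)\ge-CA$ for every $t\ge1$.

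If $u\ge\tilde u$ are two solutions, then
\[
(u-\tilde u)'=w(u)-w(\tilde u)\le-V''(u)(u-\tilde u)\le-c_0w(u)(u-\tilde u).
\]
At time $1$ their difference is at most $CA^2+E$. For $t\ge C(A^2+E)$,
\[
\int_1^tw(u)=\theta(t-1)+u(t)-u(1)-D(t)+D(1)\ge\theta t/2,
\]
and the claim follows. For the reflecting row, $u\ge0$ and the drift is $-\gamma$ while $u>0$. The upper bound follows in the same way. The larger of two solutions hits $0$ before time $C(A^2+E)$, and they agree afterwards.
\end{proof}

\subsection{Burke property and loss of memory}

Suppose that the input is a standard Brownian motion independent of the noise. The gap is then a diffusion with generator $\partial^2-(V'+\theta)\partial$, or with generator $\partial^2-\gamma\partial$ and reflection at $0$. It is reversible with respect to its \emph{stationary law}. This is $\nu_\theta$ in the first case and the exponential law of rate $\gamma$ in the second. The next lemma is the Burke property of \cite{OY1}.

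\begin{lemma}\label{l:burke}
If $u(0)$ has the stationary law, then $\big(u(t-r),\,o(t)-o(t-r)\big)_{0\le r\le t}$ has the law of $\big(u(r),\,h(r)-h(0)\big)_{0\le r\le t}$. In particular, $o-o(0)$ is a standard Brownian motion on $[0,t]$, independent of $u(t)$.
\end{lemma}

\begin{proof}
The gap is driven by $B-h$, so it is independent of $S=B+h$. We have $\d(o+h)=\d S+\d\mathcal A$. Here $\mathcal A(r)$ is $\int_0^r(w(u)-\theta)$ for the $V$-row, and the local time term at $0$ minus $\gamma r$ for the reflecting row. The increment of $\mathcal A$ over an interval is a functional of $u$ that is unchanged when the path is reversed. Now reverse $u$ and $S$ in the identities $2\,\d h=\d S+\d\mathcal A-\d u$ and $2\,\d o=\d S+\d\mathcal A+\d u$.
\end{proof}

\begin{cor}\label{c:tandem}
Run $j\le N$ $V$-rows from time $t_0$, the output of each being the input of the next. Suppose that the first input is a Brownian motion with drift $b$, $|b|\le K^{-7}$, at least until time $t_0+N\ell$. Start the rows once with independent $\nu_{\theta+b}$ gaps and once from $-\infty$. Then w.o.p. the two final outputs differ by at most $N\e^{-K}$ after time $t_0+N\ell$.
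\end{cor}

\begin{proof}
Apply Lemma \ref{l:burke} with $\theta+b$ in place of $\theta$. In the first system, until time $t_0+N\ell$, every input is a Brownian motion with drift $b$ and every gap has law $\nu_{\theta+b}$. So w.o.p. the inputs and noises are $CK^3$-regular on intervals of length $\ell$, and the gaps at the times $t_0+i\ell$ are at most $K^2$. By Lemma \ref{l:path}, monotonicity and induction on $i$, the $i$th outputs of the two systems differ by at most $i\e^{-c\ell}$ after time $t_0+i\ell$.
\end{proof}

\begin{lemma}\label{l:mix}
Let a row of either type have standard Brownian input on $[0,\infty)$ and a deterministic initial gap at most $\sqrt\ell$. For $t\ge\ell$, the law of $\big((o(r))_{r\le t},u(t)\big)$ is within $\e^{-\sqrt\ell}$ in total variation of the product of its first marginal and the stationary law.
\end{lemma}

\begin{proof}
Let $\eps=\e^{-\sqrt\ell}/10$. Take two initial gaps, each either stationary or at most $\sqrt\ell$, and run them with the same input and noise. Apply Lemma \ref{l:path} with $A=\ell^{1/3}$ and $E=\ell^{2/3}$. With probability at least $1-\eps$, the gaps at time $\ell/2-1$ are within $\eps$, and they are equal for the reflecting row. For the $V$-row, during the next unit of time add to the second noise a drift of size $\eps$ directed toward the first solution, until the two meet. As $w$ is nonincreasing, on the above event they meet by time $\ell/2$. By Girsanov's theorem and Pinsker's inequality, this drift changes the joint law of the initial gaps, the input and the second noise by at most $\eps$.

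There are two consequences. First, $u(\ell/2)$ is within $2\eps$ of the stationary law. Second, take the two initial gaps independent and stationary. We find that for a stationary row and $t'\ge\ell/2$, the variable $u(0)$ is independent of the pair formed by $u(t')$ and the input increments on $[0,t']$, up to an error $2\eps$. By Lemma \ref{l:burke}, $u(t')$ is then independent of the pair formed by $u(0)$ and the output increments on $[0,t']$, up to the same error. The Markov property at time $\ell/2$ combines these two statements.
\end{proof}

\section{Replacement of one row}\label{s:rep}

\subsection{Gluing the two rows}

Feed the same input $h$ to a $V$-row and a reflecting row with independent noises. For an interval $J=[J_-,J_+]$, let $H_J$ be the path equal to $Th$ to the left of $J$, to $Rh$ to the right of $J$, and on $J$ to an independent Brownian bridge from $Th(J_-)$ to $Rh(J_+)$. For a functional $F$, let $F_J$ be the average of $F(H_J)$ over this bridge. Put $\Delta_J:=Rh(J_+)-Th(J_-)$.

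\begin{lemma}\label{l:glue}
For $K^{50}\le L\le N^{20}$ there is a function $\omega_L:\rr\to\rr$ with $|\omega_L-1|\le CK^{60}L^{-2}$ and the following property. Let $J\subset G\subset I$ be intervals with $|J|=L$, $|I|\le10L$ and $\mathrm{dist}(G,\partial I)\ge3\ell$. Fix the input and the noise increments outside $I$. Assume that both gaps at $I_-$ are at most $K^9$, and that the input on $I$ is a Brownian bridge with $|h(I_+)-h(I_-)|\le K^4(1+|I|)^{1/2}$. Then, with $\omega_J:=\omega_L(\Delta_J)$, every bounded measurable $F$ satisfies
\[
\big|\ee[\omega_J(F_J-F_G)]\big|\le\e^{-K}\|F\|_\infty.
\]
\end{lemma}

\begin{proof}
Set
\[
t_0=G_-+\kappa_2,\quad t_1=J_-+\kappa_2,\quad t_2=t_1+\ell,\quad t_3=J_++\gamma^{-2},\quad t_4=G_++\gamma^{-2},\quad t_5=I_+-1.
\]
On $[I_-,t_5]$, the bridge has a density with respect to Brownian motion which depends only on $h(t_5)$ and is at most $|I|^{1/2}\e^{K^8}$. After time $t_5$, the evolution of $o^R$ depends on the past only through $h(t_5)$ and $o^R(t_5)$, and we can average over it. So it suffices to prove the estimate with $\e^{-cK^{10}}$ in place of $\e^{-K}$, for a Brownian input on $[I_-,t_5]$, and for an $F$ which may also depend on $h(t_5)$.

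\emph{Step 1: independent pieces.} The paths $H_J$ and $H_G$ use $o^V$ only before $t_1$ and $o^R$ only after $t_3$. We make three changes, each of which costs $C\e^{-\sqrt\ell}=C\e^{-K^{10}}$ in total variation.
\begin{itemize}
\item Restart the reflecting row at time $t_1$ with gap $0$. By Lemmas \ref{l:mix} and \ref{l:path}, this changes its output after $t_2$ only with the stated probability. Relative to $h(t_1)$, the restarted row is independent of everything before $t_1$.
\item Replace $u^V(t_0)$ by an independent stationary variable, keeping $o^V$ up to $t_0$ and the later increments of the input and noises. This is Lemma \ref{l:mix}.
\item In the same way, replace the gap $u^R(t_2)$ of the restarted row by an independent stationary variable.
\end{itemize}
Now apply Lemma \ref{l:burke} on $[t_0,t_1]$ and on $[t_2,t_4]$. The following six objects are independent:
\begin{itemize}
\item the path $\mathcal L$ of $o^V$ up to time $t_0$;
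\item the increments of $o^V$ on $[t_0,t_1]$, which are Brownian;
\item the gap $U=u^V(t_1)$, which has law $\nu_\theta$;
\item the variable $Y=o^R(t_2)-h(t_1)$;
\item the increments of $o^R$ on $[t_2,t_4]$, which are Brownian;
\item the pair $\mathcal R$ formed by $u^R(t_5)$ and the increments of $o^R$ on $[t_4,t_5]$.
\end{itemize}
Moreover,
\[
\Delta_J=\big(o^R(t_3)-o^R(t_2)\big)+\zeta,\qquad \zeta:=Y-U+\kappa_1-\gamma^{-1}.
\]
The first term is Gaussian with variance $L-v$, where $v:=\ell+\kappa_2-\gamma^{-2}$.

\emph{Step 2: three moments of $\zeta$.} Start a reflecting row at $t_1$ with an independent stationary gap $U'$. Its output increment over $[t_1,t_2]$ has law $\mathcal N(0,\ell)$ by Lemma \ref{l:burke}. By Lemma \ref{l:path}, this increment equals $Y-U'$ except with probability $\e^{-\sqrt\ell}$. The explicit formula for the reflecting row gives $\ee\,\e^{|Y|/\sqrt\ell}\le C$. So, up to errors $\e^{-cK^{10}}$, the first three cumulants of $Y$ are $\gamma^{-1}$, $\ell-\gamma^{-2}$ and $2\gamma^{-3}=\kappa_3$. Those of $\zeta$ are therefore $0$, $v$ and $0$, up to the same errors. Also $\ee\,\e^{|\zeta|/\sqrt\ell}\le C$.

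\emph{Step 3: the weight.} Let $\varphi_L$ be the density of $\mathcal N(0,L)$. The density of $\Delta_J$ is $\tilde\varphi_L(x)=\ee\varphi_{L-v}(x-\zeta)$, while $\varphi_L(x)=\ee\varphi_{L-v}(x-\zeta')$ with $\zeta'\sim\mathcal N(0,v)$. Fix $|x|\le K^5\sqrt L$ and let $g(z)=\varphi_{L-v}(x-z)/\varphi_{L-v}(x)$. The first three derivatives of $g$ at $0$ are bounded, and
\[
|g^{(4)}(z)|\le CL^{-2}\big(K^5+|z|/\sqrt L\big)^4\e^{2K^5|z|/\sqrt L}.
\]
Taylor's formula and Step 2 give $|\ee g(\zeta)-\ee g(\zeta')|\le CK^{20}\ell^2L^{-2}$. Also $\ee g(\zeta')=\varphi_L(x)/\varphi_{L-v}(x)\ge1/2$. Define $\omega_L=\varphi_L/\tilde\varphi_L$ for $|x|\le K^5\sqrt L$ and $\omega_L=1$ otherwise. It satisfies the required bound. Both densities give mass at most $\e^{-cK^{10}}$ to $\{|x|>K^5\sqrt L\}$, so in the expectation we may replace $\omega_L$ by $\varphi_L/\tilde\varphi_L$.

Under the measure weighted by $(\varphi_L/\tilde\varphi_L)(\Delta_J)$, the increments of $H_J$ on $G$ are exactly those of a Brownian motion, independent of $(\mathcal L,\mathcal R)$. The variables $\mathcal L$, $\mathcal R$ and $\Delta_G$ determine both $h(t_5)$ and the path $H_J$ outside $G$. Given these variables, $H_J$ is a Brownian bridge on $G$, and so is $H_G$. The weighted expectation of $F_J-F_G$ is therefore zero.
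\end{proof}

\subsection{A multiscale identity}

Let $L_i:=2^i\lceil K^{50}\rceil$ for $0\le i\le r$, where $L_r\le N^{20}$. A \emph{box} is an interval $[(j-5)L_i,(j+5)L_i]$ with $j\in\zz$. For a box $I$, let $O_I(F)$ be the maximum of $|F_G-F_{G'}|$ over intervals $G,G'\subset I$ with integer endpoints. The next lemma is purely algebraic.

\begin{lemma}\label{l:stokes}
Suppose that $F$ depends only on the path in a bounded window. Then
\[
F(Rh)-F(Th)=\sum_I\Xi_I(F)+\sum_{|I|=10L_r}\Xi_I^*(F),
\]
where $I$ runs over the boxes meeting the window. Each $\Xi_I(F)$ is a sum of at most $C$ terms $\pm\omega_J(F_J-F_G)$, with intervals $J\subset G\subset I$ as in Lemma \ref{l:glue} that do not depend on $F$. Moreover, $\Xi_I(F)$ and $\Xi^*_I(F)$ are at most $K^C|I|^{-2}O_I(F)$ in absolute value.
\end{lemma}

\begin{proof}
Write $\omega_{i,j}$ for the weight of $[jL_i,(j+1)L_i]$, and $F_{i,j}$ for $F_G$ with $G=[(j-1)L_i,(j+1)L_i]$. Put
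\[
e_{i,j}:=\omega_{i,j}(F_{i,j}-F_{i,j+1}),\qquad v_{i,j}:=\omega_{i,2j}(F_{i,2j}-F_{i+1,j}).
\]
Each has the form $\omega_J(F_G-F_{G'})$ with $J\subset G\cap G'$, so it is a difference of two terms of the required form. Each vanishes when its intervals lie on one side of the window. Let
\[
\xi_{i,j}:=e_{i+1,j}-e_{i,2j}-e_{i,2j+1}+v_{i,j}-v_{i,j+1}.
\]
The terms $v_{i,j}$ telescope in $j$, so $\sum_j\xi_{i,j}=\sum_je_{i+1,j}-\sum_je_{i,j}$. Also $\sum_j(F_{r,j}-F_{r,j+1})=F(Rh)-F(Th)$. Hence
\[
F(Rh)-F(Th)=\sum_je_{0,j}+\sum_{i<r}\sum_j\xi_{i,j}+\sum_j(1-\omega_{r,j})(F_{r,j}-F_{r,j+1}).
\]
Assign $e_{0,j}$ to the box of length $10L_0$ centered at $jL_0$, and $\xi_{i,j}$ to the box of length $10L_i$ centered at $2jL_i$. This defines $\Xi_I$, and the last sum defines $\Xi_I^*$.

If every weight is replaced by $1$, then $\xi_{i,j}$ becomes $0$. So in $\xi_{i,j}$ we may replace each weight $\omega$ by $\omega-1$, which is $O(K^{60}L_i^{-2})$. The bound for $e_{0,j}$ holds because $L_0\le K^C$, and the bound for $\Xi_I^*$ is immediate.
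\end{proof}

\subsection{Proof of Proposition \ref{p:rep}}

Let $h=\Lambda_k$, so that $Rh$ has the law of $\Lambda_{k+1}$. Subtracting a constant, we may assume $|F|\le\eta$. Choose $r$ such that $L_r\le k^{2/3}K^{-30}<2L_r$. For a box $I$, write
\[
a:=K^6|I|^{1/2}\le4k^{1/3}K^{-9}.
\]

Let $\G$ be the event that the conclusions of Lemma \ref{l:shape} hold and both noises are $K$-regular on $D_k$. It holds w.o.p. On $\G$ we have $\sup h\le CKk^{1/3}$. By comparison with a constant input and Lemma \ref{l:path}, the outputs obey a bound of the same form. So the gaps at the left end of $4\W_k$ are at most $CK^4k^{1/3}$. A second use of Lemma \ref{l:path}, with $A=K^4$, shows that both gaps lie in $[-K^9,K^9]$ throughout $3\W_k$. All boxes meeting $2\W_{k+1}$ lie well inside this interval.

\emph{Step 1: only near collisions contribute.} Condition on the lower eigenvalues at all times, on $h$ outside $I$, and on the noise increments outside $I$. Let $\mathcal N_I$ be the event that the gaps at $I_-$ and the increment of $h$ over $I$ satisfy the hypotheses of Lemma \ref{l:glue}, and that
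\[
\min\{h(I_-),h(I_+)\}\ge\max_I\Lambda_k^{(2)}+a/2.
\]
This event is determined by the conditioning. By the Gibbs property (Appendix \ref{a:dbm}), on $\mathcal N_I$ the law of $h$ on $I$ is within $\e^{-cK^{12}}$ of that of a free bridge. So $\ee[\Xi_I\1_{\mathcal N_I}]$ is negligible by Lemma \ref{l:glue}. By the regularity of the top two lines, $\G\setminus\mathcal N_I$ is contained in $\mathcal C_I:=\{h(I_-)-\Lambda_k^{(2)}(I_-)\le a\}$. Therefore
\begin{equation}\label{step1}
|\ee\,\Xi_I|\le K^C|I|^{-2}\,\ee[O_I(F)\1_{\G\cap\mathcal C_I}]+\negl
\end{equation}

\emph{Step 2: only near maximizers contribute.} Fix one functional $\Phi=\Phi_i$, which we may assume is not identically $-\infty$. With $y$ running over the integers, set
\[
A(y):=\Phi(\delta_y),\qquad M(h):=\max_y\big(h(y)+A(y)\big),\qquad m_I:=h(I_-)+\max_{y\in I}A(y),
\]
\[
\E_I:=\big\{m_I\in[x-2a,x+\eta+2a],\ M(h)\le m_I+a\big\}.
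\]
Work on $\G$, and discard an event of negligible probability for the auxiliary bridges. Then every $H_G$ with $G\subset I$ is within $CK^4|I|^{1/2}$ of $h$ near the window. By \eqref{max},
\[
|\Phi(H_G)-M(h)|\le a/10,\qquad \Phi(H_G|_I)\le m_I+a/10,\qquad M(h)\ge m_I-a/10.
\]
The paths $H_G$ agree outside $I$. If $M(h)>m_I+a$, then \eqref{cut} shows that the values $\Phi(H_G)$ agree up to a negligible error. If $M(h)\le m_I+a$ but $\E_I$ fails, these values all lie on the same side of $[x,x+\eta]$. In all cases,
\begin{equation}\label{step2}
|\langle\Phi(H_G)\rangle-\langle\Phi(H_{G'})\rangle|\le\min\{a,\eta\}\1_{\E_I}+\negl
\end{equation}
For a fixed value of $h(I_-)$, the event $\E_I$ is decreasing in $h$. Lemma \ref{l:contact} gives
\begin{equation}\label{step2b}
\pp[\E_I\cap\mathcal C_I]\le CK^9a^3k^{-1}\,\pp[\E_I]+\negl
\end{equation}

\emph{Step 3: there are few near maximizers.} Let $\psi$ be the trapezoid of height $2a$ over $I$, defined before Lemma \ref{l:shift}. Its support has length at most $CK^{21}|I|$. On $\E_I\cap\G$ we have $M(h+\psi)\ge m_I+2a-a/10>M(h)$. So every maximizer of $h+\psi+A$ lies in the support of $\psi$, and $M(h+\psi)\in[x-2a,x+\eta+5a]$. By Lemma \ref{l:shift},
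\[
\pp[\E_I]\le C\,\pp\big[\text{all maximizers of }h+A\text{ lie in }\mathrm{supp}\,\psi,\ M(h)\in[x-2a,x+\eta+5a]\big]+\negl
\]
Among the boxes of one length, at most $CK^{21}$ of these supports contain a given point. On $\G$ we also have $|\Phi(Rh)-M(h)|\le a$. Summing over the boxes of one length, we get
\begin{equation}\label{step3}
\sum_I\pp[\E_I]\le CK^{21}\,\pp\big[\Phi(\Lambda_{k+1})\in[x-6a,x+\eta+6a]\big]+\negl
\end{equation}

\emph{Step 4: summation.} Combine \eqref{step1}--\eqref{step3}, average over $i$ with the weights $\mu_i$, and use
\[
|I|^{-2}\cdot\min\{a,\eta\}\cdot\frac{a^3}k=\frac{K^{24}}k\min\Big\{1,\frac\eta a\Big\}.
\]
The terms $\Xi_I^*$ are bounded by \eqref{step2} and \eqref{step3} alone. They lack the factor $a^3/k$, but at the top scale this factor is at least $K^{-27}$. Rounding each $6a$ up to a power of $2$, which is at most $a_*$, completes the proof. \qed

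\section{Localization}\label{s:loc}

Define
\[
q_n^b(s):=bs+\tfrac12n\kappa_3b^2,\qquad p_n(s):=\min_bq_n^b(s)=-\frac{s^2}{2\kappa_3n}.
\]
Given levels $m<n$ and a point $s$, put $b_s:=-s/(\kappa_3n)$ and $y_s:=sm/n$.

\subsection{Estimates on one scale}

We use the identity of Rains \cite{R} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, in the form proven in \cite[Proposition 6.1]{LNS}:
\begin{equation}\label{EJS}
\ee\exp\big((\theta_1-\theta_2)W_{j,t}(\theta_1,\theta_2)\big)=\Big(\frac{Z(\theta_2)}{Z(\theta_1)}\Big)^j\e^{(\theta_1^2-\theta_2^2)t/2}.
\end{equation}

\begin{lemma}\label{l:scale}
The following holds w.o.p. for all $K^{30}\le n\le N$ and $1\le m<n$. For all $y\in\zz$, $s\in D_n$ and $|b|\le K^3n^{-1/3}$,
\begin{equation}\label{upper}
T_{m,n}\delta_y(s)\le q^b_{n-m}(s-y)+CKn^{1/3}.
\end{equation}
For every $s\in2\W_n$ there is $y\in\zz$ with $|y-y_s|\le CK^{1/2}n^{2/3}$ and
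\begin{equation}\label{lower}
T_{m,n}\delta_y(s)\ge q^{b_s}_{n-m}(s-y)-CKn^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Since $w\ge0$, w.o.p. the function $T_{m,n}\delta_y$ decreases by at most $CK$ over any interval of length at most $1$. So it suffices to treat integer $s$ and a grid of values of $b$ with mesh $N^{-3}$. Only $O(N^2)$ values of $y$ matter. By a union bound we may fix all parameters.

Let $j=n-m$, $\eps=n^{-1/3}$ and $t=z+j\kappa_2\ge0$, and set
\[
W^\pm(z):=W_{j,t}(\theta+b\pm\eps/2,\ \theta+b\mp\eps/2)-\theta t-j\kappa_1.
\]
By \eqref{EJS} and the bound $n|b|^3\le K^9\le n^{1/3}$,
\[
\log\ee\,\e^{\pm\eps W^\pm(z)}=\pm\int_{b-\eps/2}^{b+\eps/2}\big(q_j^v(z)+O(n|v|^3)\big)\d v=\pm\eps q_j^b(z)+O(1).
\]
So w.o.p. $W^+(z)\le q_j^b(z)+CKn^{1/3}$ and $W^-(z)\ge q_j^b(z)-CKn^{1/3}$.

The input $\delta_y$ lies w.o.p. below a Brownian motion with drift $b-\eps/2$ started from height $CK$ at time $y$. By monotonicity, $T_{m,n}\delta_y(s)\le W^+(s-y)+CK$; if $s-y+j\kappa_2<0$ the left side is $-\infty$. This proves \eqref{upper}. For $s\in2\W_n$, the choices $b=b_s\pm K^{1/2}n^{-1/3}$ give
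\begin{equation}\label{penalty}
T_{m,n}\delta_y(s)\le q_j^{b_s}(s-y)-K^{1/2}n^{-1/3}|y-y_s|+CKn^{1/3}.
\end{equation}

For \eqref{lower}, take $b=b_s$ and the input
\[
h(y)=\beta(y-y_s)+b_s(y-y_s)+\tfrac12\eps|y-y_s|,
\]
where $\beta$ is an independent two-sided Brownian motion. If the rows start at the left end of $D_m$ with independent $\nu_{\theta+b-\eps/2}$ gaps, then the gaps have the same law at time $y_s$. The resulting profile at $s$ then has the law of $W^-(s-y_s)$. By Corollary \ref{c:tandem}, $T_{m,n}h(s)\ge q_j^{b_s}(s-y_s)-CKn^{1/3}$ w.o.p. By \eqref{max} and the regularity of $\beta$, some integer $y$ satisfies
\[
T_{m,n}\delta_y(s)\ge q_j^{b_s}(s-y)-n^{1/3}\big(CK+\sigma+C\sqrt{K\sigma}\big),\qquad\sigma:=|y-y_s|n^{-2/3}.
\]
Comparison with \eqref{penalty} forces $\sigma\le CK^{1/2}$, and \eqref{lower} follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:loc}}

We chain over dyadic levels, as is done for geodesics in \cite{BSS}. Call a profile $h$ at level $n$ \emph{$(n,r,E)$-good} if
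\[
h\le q_n^b+E\ \text{ on }D_n\text{ for all }|b|\le K^3n^{-1/3},\qquad h\ge p_n-E\ \text{ on }r\W_n.
\]
We work on the event of Lemma \ref{l:scale}.

\medskip
\noindent\emph{Claim.} Let $n\ge K^{30}$, $n/3\le m<n$ and $r\in\{1,2\}$. Put $r'=r$ if $m\le n/2$ and $r'=r+1$ otherwise. If $h$ is $(m,r',E)$-good, then $T_{m,n}h$ is $(n,r,E+CKn^{1/3})$-good. If also $E\le K^{5/4}n^{1/3}$, then
\begin{equation}\label{onestep}
T_{m,n}(h|_{r'\W_m})\ge T_{m,n}h-\e^{-K}\qquad\text{on }r\W_n.
\end{equation}

The upper bound on $T_{m,n}h$ follows from \eqref{max}, \eqref{upper} and the identity $q_m^b(y)+q^b_{n-m}(s-y)=q_n^b(s)$. This part does not need $m\ge n/3$. Now let $s\in r\W_n$ and $S=[y_s-Kn^{2/3},y_s+Kn^{2/3}]$. Since $|y_s|\le rK^2m^{2/3}(m/n)^{1/3}$, we have $S\subset r'\W_m$. At the point $y$ of \eqref{lower},
\[
p_m(y)=q_m^{b_s}(y)-\frac{(y-y_s)^2}{2\kappa_3m}\ge q_m^{b_s}(y)-CKn^{1/3}.
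\]
Hence $T_{m,n}h(s)\ge p_n(s)-E-CKn^{1/3}$. On the other hand, \eqref{max} and \eqref{penalty} give
\[
T_{m,n}(h|_{S^c})(s)\le p_n(s)+E+CKn^{1/3}-K^{3/2}n^{1/3}.
\]
Now \eqref{onestep} follows from \eqref{cut}. This proves the claim.
\medskip

We next show that the three profiles in the proposition are w.o.p. $(k,2,CKk^{1/3})$-good. By Lemma \ref{l:shape}, $\Lambda_k$ is $(k,3,CKk^{1/3})$-good. The claim with $m=k-1$ then covers $T_k\Lambda_{k-1}$. For $X_k$, halve $k$ repeatedly, rounding down, until reaching a level $n_*\in[K^{30},3K^{30}]$. W.o.p. $X_1\le q_1^b+CK$ for all $|b|\le\theta/2$. The upper bound just proven, with $m=1$, and the crude bound \eqref{crude} show that $X_{n_*}$ is $(n_*,2,CK^{61})$-good. Apply the claim back up the chain. The errors form a geometric series, and $K^{61}\le k^{1/3}$.

Goodness gives $|h|\le K^5k^{1/3}$ on $2\W_k$. For $k<N$, let $n_0=N$ and $n_{i+1}=\lfloor n_i/2\rfloor$, and let $n_j$ be the last term exceeding $k$. Apply the claim with $r=1$ along the levels $k,n_j,n_{j-1},\dots,n_0$. At level $n_i$ the error is at most $CKn_i^{1/3}$, so \eqref{onestep} is available at each step. By monotonicity and induction,
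\[
T_{k,n_i}(h|_{2\W_k})\ge T_{k,n_i}h-(j-i+1)\e^{-K}\qquad\text{on }\W_{n_i}.
\]
Take $i=0$. The opposite inequality is monotonicity. \qed

\section{Equilibrium case}\label{s:eq}

Here we prove Theorem \ref{t:eq}. Let $K=(\log N)^2$ and $s=t-N\kappa_2$. In this section, $T\beta$ and $R\beta$ come from stationary rows on the whole line. By Lemma \ref{l:burke} both have Brownian increments. Define
\[
\Phi_k(h):=T_{k,N}\big(h|_{[-N^{3/2},N^{3/2}]}\big)(s),\qquad \Psi_k(h):=\sup_y\big(\Lambda_k(y)-h(y)\big),\qquad Y_k:=\Phi_k(\beta)+\Psi_k(\beta),
\]
where $\Lambda_0:=0|_{\{0\}}$. Adding a constant to $\beta$ does not change $Y_k$, and $Y_N=W^{\rm Br}_{N,t}$. By Corollary \ref{c:tandem}, $\Phi_k(\beta)$ is w.o.p. negligibly close to the value at $s$ produced by $N-k$ stationary rows. Up to such errors, $Y_0$ has the law of $W^V_{N,t}$, and $Y_k=\Phi_{k+1}(T\beta)+\Psi_k(\beta)$.

Apply Lemma \ref{l:burke} to the reflecting row. It provides a Brownian motion $\tilde B$, independent of the increments of $o^R$, such that
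\[
-\beta(y)=\sup_{r\ge y}\big(\tilde B(r)-\tilde B(y)-\gamma(r-y)-o^R(r)\big).
\]
Hence $\Psi_k(\beta)=\sup(\tilde R\Lambda_k-R\beta)$, where $\tilde R$ uses the noise $\tilde B$. By \eqref{reflect},
\[
Y_{k+1}\stackrel d=\Phi_{k+1}(R\beta)+\Psi_k(\beta).
\]
Iterating the same identity shows that $W^{\rm Br}_{N,t}$ has the law of the value at $s$ produced from $\beta$ by $N$ stationary reflecting rows. Thus $W^V_{N,t}$ and $W^{\rm Br}_{N,t}$ are both sums of a centered Gaussian of variance $O(N)$ and $N$ centered stationary gaps. We may therefore subtract an affine function from $f$ and modify it outside $[-N^2,N^2]$, so that $|f|+|f'|\le CN^4$ and $|f''|\le C$. It remains to prove that
\begin{equation}\label{eqgoal}
\big|\ee[F(R\beta)-F(T\beta)]\big|\le K^C(k+1)^{-2/3},\qquad F(H):=f\big(\Phi_{k+1}(H)+\Psi_k(\beta)\big).
\end{equation}

Use Lemma \ref{l:stokes} with $L_r$ of order $N^{10}$. The terms $\Xi_I^*$ contribute $O(N^{-10})$. W.o.p. $\beta$ is $K$-regular and both gaps are bounded by $K^9$ on $[-N^{11},N^{11}]$. For a box $I$, let $\beta^I$ be obtained from $\beta$ by linear interpolation on $I$, and let
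\[
F^I(H):=f\big(\Phi_{k+1}(H)+\Psi_k(\beta^I)\big).
\]
Normalize $\beta(I_-)=0$. Condition on $\Lambda_k$, on the later rows, and on $\beta$ and the two noises outside $I$. Then $F^I$ is deterministic, so $\ee\,\Xi_I(F^I)$ is negligible by Lemma \ref{l:glue}. By linearity, we need only bound $\Xi_I(F-F^I)$.

Let $a=K^6|I|^{1/2}$ and $A(y)=\Phi_{k+1}(\delta_y)$. Let $\hat\beta(y)=\beta(y)-\beta(y_I)$, where $y_I$ is the point of $I$ nearest to $y$. Define
\[
\E_I:=\Big\{\max_{\zz}(A+\hat\beta)\le\max_{I\cap\zz}A+a\Big\},\qquad \E_I':=\Big\{\sup_\rr(\Lambda_k-\hat\beta)\le\sup_I\Lambda_k+a\Big\}.
\]
As in Step 2 of the proof of Proposition \ref{p:rep}, the values $\Phi_{k+1}(H_G)$ with $G\subset I$ differ w.o.p. by at most $a\1_{\E_I}+\negl$ Likewise $|\Psi_k(\beta)-\Psi_k(\beta^I)|\le a\1_{\E'_I}$. Since $|f''|\le C$, we have $O_I(F-F^I)\le Ca^2\1_{\E_I\cap\E_I'}+\negl$

The Gaussian process $\hat\beta$ has nonnegative covariances, so its increasing events are positively correlated \cite{P}. The event $\E_I$ is decreasing in $\hat\beta$ and $\E_I'$ is increasing. Since $A$, $\Lambda_k$ and $\hat\beta$ are independent, we obtain
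\begin{equation}\label{eqbox}
|\ee\,\Xi_I(F)|\le K^C|I|^{-1}\,\pp[\E_I]\,\pp[\E_I']+\negl
\end{equation}
The argument for \eqref{step3}, with the Brownian case of Lemma \ref{l:shift}, gives $\sum_I\pp[\E_I]\le K^C$ over the boxes of one length. There are $O(\log N)$ lengths. So \eqref{eqgoal} follows from \eqref{eqbox} and the next lemma. Summing \eqref{eqgoal} over $k<N$ proves the theorem.

\begin{lemma}
For every box, $\pp[\E_I']\le K^C|I|(k+1)^{-2/3}$.
\end{lemma}

\begin{proof}
We may assume that $k\ge k_0$ and $K^{25}|I|\le k^{2/3}$. For $g>0$, let $\tau_g$ be the leftmost maximizer of $\lambda_k(t)-\beta(t)-gt$ on $[0,\infty)$. On $\E_I'$, subtracting from $\beta$ the trapezoid of height $2a$ over $I$ w.o.p. forces all maximizers of $\Lambda_k-\beta$ into its support. By Lemma \ref{l:shift}, $\pp[\E_I']\le C\,\pp[\tau_\gamma\in S]+\negl$ for an interval $S$ of length at most $CK^{21}|I|$.

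Let $|g-\gamma|\le K^{-3}k^{-1/3}$. By Lemma \ref{l:shape}, w.o.p. $\Lambda_k(y)-\Lambda_k(0)\le CKk^{1/3}-K^{1/2}k^{-1/3}|y|$ for all $y$. A two-sided Brownian motion is w.o.p. bounded by $Kk^{1/3}+k^{-1/3}|y|$. So $\tau_g\in k\gamma^{-2}+\W_k$ w.o.p., and we may assume that $S$ meets this window. Adding the drift $g-\gamma$ to $\beta$ on the window changes its law by a density that lies in $[1/2,2]$ w.o.p. By Brownian scaling, $\tau_g$ has the law of $(\gamma/g)^2\tau_\gamma$. Hence
\[
\pp[\tau_\gamma\in S]\le2\,\pp[\tau_g\in S]+\negl=2\,\pp\big[\tau_\gamma\in(g/\gamma)^2S\big]+\negl
\]
As $g$ varies, we find at least $cK^{-3}k^{2/3}/|S|$ disjoint dilates of $S$. Averaging over them gives the claim.
\end{proof}

\appendix

\section{Estimates for Dyson Brownian motion}\label{a:dbm}

We use four known facts.
\begin{itemize}
\item \emph{Tails} \cite[Theorems 1 and 4]{LR}. For large $k$ and $|x|\le ck^{2/3}$,
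\begin{equation}\label{LR}
c\,\e^{-C|x|^3}\le\pi_k(x)\le C\e^{-c|x|^{3/2}}.
\end{equation}
\item \emph{Increments} \cite[Section 4]{DV}. For $\lambda\in\{\lambda_k,\lambda_k^{(2)}\}$, $x>0$ and $0<s\le Ctk^{-1/3}$,
\begin{equation}\label{DV}
\pp\big[|\lambda(t+s)-\lambda(t)-s\sqrt{k/t}|>x\sqrt s\big]\le C\e^{-cx^{3/2}}.
\end{equation}
\item \emph{Gibbs property} \cite{CH,DV}. Given the lower eigenvalues at all times and $\lambda_k$ outside an interval in $(0,\infty)$, the path $\lambda_k$ on that interval is a Brownian bridge conditioned to stay above $\lambda_k^{(2)}$. The same then holds for $\Lambda_k$ and $\Lambda_k^{(2)}$.
\item \emph{Monotonicity} \cite[Lemma 4.3.6]{AGZ}. Two Dyson Brownian motions with coordinatewise ordered starting points can be coupled so that they stay ordered.
\end{itemize}
We also use Pr\'ekopa's theorem that marginals of log-concave functions are log-concave; see \cite{BK} for its application to eigenvalues. Throughout this appendix, $k_0/2\le k\le N$.

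\begin{lemma}\label{l:gue}
The density $\rho_k$ of $\chi_k$ satisfies, for $|x|\le k^{1/2}$,
\[
c\,\pi_k(x)\le\rho_k(x)\le C(1+|x|)^3\pi_k(x),\qquad |(\log\rho_k)'(x)|\le C(1+|x|)^3.
\]
\end{lemma}

\begin{proof}
The density of the ordered eigenvalues is log-concave. Hence so are $\rho=\rho_k$, its distribution function $P$, and $1-P$. Therefore
\[
(\log\rho)'(x)\le\frac{\rho(x)}{P(x)}\le-\log P(x-1),\qquad -(\log\rho)'(x)\le\frac{\rho(x)}{1-P(x)}\le-\log(1-P(x+1)).
\]
The upper bounds now follow from \eqref{LR}. The function $\rho\circ P^{-1}$ is concave on $(0,1)$, which gives $\rho\ge\pi_k\sup\rho$. Finally, $\sup\rho\ge c$ by \eqref{LR}.
\end{proof}

\begin{lemma}\label{l:shape}
The following hold w.o.p.
\begin{enumerate}
\item[\rm(i)] $\Lambda_k(s)\le bs+k\kappa_3b^2/2+CKk^{1/3}$ for all $s\in\rr$ and $|b|\le K^3k^{-1/3}$.
\item[\rm(ii)] $\Lambda_k(s)\ge-s^2/(2\kappa_3k)-CKk^{1/3}$ for $s\in4\W_k$.
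\item[\rm(iii)] $\Lambda_k$ and $\Lambda_k^{(2)}$ are $K^4$-regular on $4\W_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{LR} and \eqref{DV} with $|x|=K$ on a grid of mesh $N^{-3}$ in $[0,N^3]$. By Weyl's inequality, w.o.p. the eigenvalues move by at most $1$ between grid points. Hence $|\lambda_k(t)-2\sqrt{kt}|\le K\sqrt t\,k^{-1/6}+C$ for $t\le N^3$. Taylor expansion and $\gamma^{-3}=\kappa_3/2$ give (ii). With $k'=k+CKk^{1/3}$ we also get
\[
\lambda_k(t)\le2\sqrt{k't}+C\le(\gamma+b)t+\frac{k'}{\gamma+b}+C,
\]
and expanding in $b$ gives (i) in this range. For $t\ge N^3$, bounding the matrix entries shows that w.o.p. $\lambda_k(t)\le\gamma t/2$, which suffices.

For the times $t$ corresponding to $4\W_k$ we have $|\sqrt{k/t}-\gamma|\le CK^2k^{-1/3}$. So by \eqref{DV} both lines are $CK^2$-regular on subintervals of length $k^{2/3}$. Adding up at most $CK^2$ such subintervals gives (iii).
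\end{proof}

The \emph{trapezoid of height $b\ge1$ over $I$} is the function $\psi$ that equals $b$ on $I$, vanishes at distance at least $K^9b^2$ from $I$, and is linear in between.

\begin{lemma}\label{l:shift}
If $I\subset3\W_k$ and $1\le b\le k^{1/3}K^{-5}$, then every measurable set of paths $\E$ satisfies
\[
\pp[\Lambda_k+\psi\in\E]\le C\,\pp[\Lambda_k\in\E]+\negl
\]
The same holds for the increments of a Brownian motion, with either $\psi$ or $-\psi$, for any bounded $I$ and $1\le b\le N^C$.
\end{lemma}

\begin{proof}
The support of $\psi$ lies in $4\W_k$. Apply the Gibbs property there. Since $\psi\ge0$, a path $h$ above $\Lambda_k^{(2)}$ stays above it when $\psi$ is added. By the Cameron-Martin formula for the bridge, every functional $g\ge0$ satisfies
\[
\ee g(\Lambda_k+\psi)\le\ee\Big[g(\Lambda_k)\exp\Big(\int\psi'\,\d\Lambda_k\Big)\Big].
\]
Take $g(h)=\1_\E(h)\1\{\int\psi'\d h\le1\}$. If $\Lambda_k$ is $K^4$-regular, then $\int\psi'\,\d(\Lambda_k+\psi)\le CK^{-1/2}\le1$, and the claim follows. For Brownian motion there is no constraint, so the sign of $\psi$ is irrelevant.
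\end{proof}

\begin{lemma}\label{l:contact}
Let $z\in3\W_k$. Let $\E$ be a measurable set of paths such that $h\in\E$, $h'\le h$ and $h'(z)=h(z)$ imply $h'\in\E$. Then for all $a>0$,
\[
\pp\big[\Lambda_k\in\E,\ \Lambda_k(z)-\Lambda_k^{(2)}(z)\le a\big]\le CK^9\,\frac{a^3}k\,\pp[\Lambda_k\in\E]+\e^{-K}.
\]
\end{lemma}

\begin{proof}
Let $t=k\gamma^{-2}+z$, which is of order $k$. Write the eigenvalues at time $t$ as $\sqrt t\,y$ and $\sqrt t\,(y-g_j)$, with $0<g_2<\dots<g_k$. Given $y$, the density of $g$ on this cone is
\[
p(g)\propto\prod_jg_j^2\,\e^{-(y-g_j)^2/2}\prod_{i<j}(g_i-g_j)^2.
\]

\emph{Step 1: decorrelation.} Given $(y,g)$, the past and the future are independent. The future is a Dyson Brownian motion started from these eigenvalues. By time inversion, so is the past, up to an increasing change of variables in space. By monotonicity, $\pp[\Lambda_k\in\E\mid y,g]$ is nondecreasing in $g$. The density $p$ is log-supermodular, because each factor $(g_j-g_i)_+^2$ is a log-concave function of a difference. The FKG inequality for such densities \cite{KR} gives, for all $r>0$,
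\[
\pp[\Lambda_k\in\E,\ g_2\le r\mid y]\le\pp[\Lambda_k\in\E\mid y]\ \pp[g_2\le r\mid y].
\]
By \eqref{LR} we may assume that $|y-2\sqrt k|\le Kk^{-1/6}$. It remains to show that $\pp[g_2\le r\mid y]\le CK^9k^{1/2}r^3$, and to take $r=a/\sqrt t$. From now on all expectations are conditional on $y$.

\emph{Step 2: the typical gap.} Let $S=\sum_jg_j^{-1}$ and $S_2=\sum_jg_j^{-2}$. If $\varrho$ is the density of $y$, then differentiation gives $(\log\varrho)'(y)=2\ee S-y$. By Lemma \ref{l:gue}, this is $O(K^3k^{1/6})$. The integral of $\sum_j\partial_j(g_j^{-1}p)$ vanishes, since $g_j^{-1}p$ vanishes on the boundary of the cone. Computing the derivatives gives
\[
\ee\big[2S_2-S^2+yS-(k-1)\big]=0.
\]
The Hessian of $-\log p$ dominates the diagonal matrix with entries $2g_j^{-2}$. The Brascamp-Lieb inequality \cite{BL} bounds $\Var S$ by the mean of $\langle\nabla S,\mathrm{Hess}(-\log p)^{-1}\nabla S\rangle$, so $\Var S\le\ee S_2/2$. Combining these facts,
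\[
\tfrac32\,\ee S_2\le(\ee S-y/2)^2+k-y^2/4\le CK^6k^{1/3}.
\]
By Markov's inequality, $\pp[g_2>m]\ge1/2$ with $m=cK^{-3}k^{-1/6}$.

\emph{Step 3: small gaps.} By Pr\'ekopa's theorem, $g_2$ has density $g^2f(g)$ with $f$ log-concave. Since this density integrates to $1$, there is $g_*\in[m/2,3m/4]$ with $f(g_*)\le16m^{-3}$. Suppose that $f\ge16\e^Am^{-3}$ somewhere in $(0,m/2]$, with $A>0$. Then log-concavity gives $f(g)\le16m^{-3}\e^{-A(g/m-3/4)}$ for all $g\ge m$. For a large absolute constant $A$, this contradicts $\pp[g_2>m]\ge1/2$. So $f\le Cm^{-3}$ on $(0,m/2]$, and $\pp[g_2\le r]\le C(r/m)^3$ for all $r>0$.
\end{proof}

\section{Positivity of $\kappa_3$}\label{a:kappa}

The polynomial $g(u)=(u-\kappa_1)^2-(\kappa_3/\kappa_2)(u-\kappa_1)-\kappa_2$ is orthogonal to affine functions in $L^2(\nu_\theta)$ and has two distinct real roots. The function $V'+\theta$ is concave and not affine. Let $l$ be the affine function that agrees with it at these roots. Then $(V'+\theta-l)g$ is nonpositive and not identically zero. Integration by parts gives
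\[
-\frac{\kappa_3}{\kappa_2}=\int g'\,\d\nu_\theta=\int(V'+\theta)g\,\d\nu_\theta=\int(V'+\theta-l)g\,\d\nu_\theta<0.
\]

\begin{thebibliography}{99}\small
\bibitem{AGZ} G. Anderson, A. Guionnet, O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge Univ. Press, 2010.
\bibitem{BS} J. Baik, T. Suidan. A GUE central limit theorem and universality of directed first and last passage site percolation. \emph{Int. Math. Res. Not.}, 2005.
\bibitem{BBBK} J. Baslingker, R. Basu, S. Bhattacharjee, M. Krishnapur. Optimal tail estimates in $\beta$-ensembles and applications to last passage percolation. arXiv:2405.12215.
\bibitem{BK} J. Baslingker, M. Krishnapur. Log-concavity in one-dimensional Coulomb gases and related ensembles. Preprint, 2024.
\bibitem{BSS} R. Basu, S. Sarkar, A. Sly. Coalescence of geodesics in exactly solvable models of last passage percolation. \emph{J. Math. Phys.} 60, 2019.
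\bibitem{BM} T. Bodineau, J. Martin. A universality property for last-passage percolation paths close to the axis. \emph{Electron. Commun. Probab.} 10, 2005.
\bibitem{BCF} A. Borodin, I. Corwin, P. Ferrari. Free energy fluctuations for directed polymers in random media in $1+1$ dimension. \emph{Comm. Pure Appl. Math.} 67, 2014.
\bibitem{BJ} P. Bougerol, T. Jeulin. Paths in Weyl chambers and random matrices. \emph{Probab. Theory Related Fields} 124, 2002.
\bibitem{BL} H. Brascamp, E. Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems. \emph{J. Funct. Anal.} 22, 1976.
\bibitem{CH} I. Corwin, A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195, 2014.
\bibitem{DV} D. Dauvergne, B. Vir\'ag. Bulk properties of the Airy line ensemble. \emph{Ann. Probab.} 49, 2021.
\bibitem{DGP} J. Diehl, M. Gubinelli, N. Perkowski. The Kardar-Parisi-Zhang equation as scaling limit of weakly asymmetric interacting Brownian motions. \emph{Comm. Math. Phys.} 354, 2017.
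\bibitem{EJS} E. Emrah, C. Janjigian, T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.
\bibitem{FF} P. Ferrari, R. Frings. Finite time corrections in KPZ growth models. \emph{J. Stat. Phys.} 144, 2011.
\bibitem{FSW} P. Ferrari, H. Spohn, T. Weiss. Brownian motions with one-sided collisions: the stationary case. \emph{Electron. J. Probab.} 20, 2015.
\bibitem{JM} I. Johnstone, Z. Ma. Fast approach to the Tracy-Widom law at the edge of GOE and GUE. \emph{Ann. Appl. Probab.} 22, 2012.
\bibitem{KR} S. Karlin, Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10, 1980.
\bibitem{KMT} J. Koml\'os, P. Major, G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 1975.
\bibitem{LNS} B. Landon, C. Noack, P. Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. arXiv:2011.12812.
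\bibitem{LS1} B. Landon, P. Sosoe. Upper tail bounds for stationary KPZ models. arXiv:2208.01507.
\bibitem{LS2} B. Landon, P. Sosoe. Tail bounds for the O'Connell-Yor polymer. arXiv:2209.12704.
\bibitem{LR} M. Ledoux, B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15, 2010.
\bibitem{O} N. O'Connell. Directed polymers and the quantum Toda lattice. \emph{Ann. Probab.} 40, 2012.
\bibitem{OY1} N. O'Connell, M. Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} 96, 2001.
\bibitem{OY2} N. O'Connell, M. Yor. A representation for non-colliding random walks. \emph{Electron. Commun. Probab.} 7, 2002.
\bibitem{P} L. Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.} 10, 1982.
\bibitem{QS} J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.
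\bibitem{R} E. Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.
\bibitem{SS} T. Sasamoto, H. Spohn. Point-interacting Brownian motions in the KPZ universality class. \emph{Electron. J. Probab.} 20, 2015.
\bibitem{SX} K. Schnelli, Y. Xu. Convergence rate to the Tracy-Widom laws for the largest eigenvalue of Wigner matrices. arXiv:2102.04330.
\bibitem{SV} T. Sepp\"al\"ainen, B. Valk\'o. Bounds for scaling exponents for a $1+1$ dimensional directed polymer in a Brownian environment. \emph{ALEA} 7, 2010.
\bibitem{TV} T. Tao, V. Vu. Random matrices: universality of local eigenvalue statistics. \emph{Acta Math.} 206, 2011.
\bibitem{WFS} T. Weiss, P. Ferrari, H. Spohn. \emph{Reflected Brownian Motions in the KPZ Universality Class}. Springer, 2017.
\end{thebibliography}

\end{document}
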